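\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}

\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\R{{\mathbf R}}
\def\F{{\mathbf F}}
\def\A{{\mathbf A}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\cP{{\mathcal P}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SL}{SL}
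\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}

\begin{document}
\title{A Lagrangian lifting law and elliptic curves over cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove a lifting law that carries cubic polynomials to Lagrangian subspaces of the space of twisted Bhargava cubes, and use it to perform $2$-descent on a fixed elliptic curve over a varying cubic field. We deduce that an elliptic curve over $\Q$ with no rational point of order two acquires no new points over $\gg X/(\log X)^{C}$ of the cubic fields of discriminant at most $X$. Apart from the logarithm, this is best possible. \end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} Let $E$ be an elliptic curve over $\Q$. A basic question is how often $E(K)$ is larger than $E(\Q)$, as $K$ runs through the number fields of a given degree. In degree two this is the study of quadratic twists, where $2$-descent is helped by the fact that all twists have the same $2$-torsion. In degree three, the Galois module that governs $2$-descent changes with $K$. Families with a varying Galois module are the usual territory of \emph{arithmetic invariant theory}: one identifies Selmer elements with integral orbits and counts the orbits, as in \cite{BS}. Gan--Savin \cite{GanSavin} and Pollack \cite{Pollack} studied the orbits on twisted forms of Bhargava's space of cubes \cite{HCL}. We use such a form, twisted by the $2$-division field of $E$, to study the question above in degree three.

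\subsection{Stability in cubic fields} The number of cubic fields with $|\disc K| \leq X$ is asymptotic to a constant times $X$ \cite{DH}. Our main result produces almost that many in which $E$ has no new points.

\begin{theorem}\label{introThm1} There is an absolute constant $C$ with the following property. If $E$ is an elliptic curve over $\Q$ with $E(\Q)[2]=0$, then for large $X$ there are $\gg_E X/(\log X)^C$ totally real non-Galois cubic fields $K$ with $\disc K \leq X$ and
\[ E(K) = E(\Q), \qquad \Sel_2(E/K) = \Sel_2(E/\Q). \]
\end{theorem}

Nothing is assumed about the rank of $E$, its reduction, or its Tate--Shafarevich group. The theorem is deduced from a bound for the average size of a Selmer group. Roughly, the bound is as follows; see Theorem \ref{thm:main} for the precise statement.

\begin{theorem}\label{introThm2} Let $E$ be as above, and prescribe the completions of a cubic field at finitely many places. There is an explicit family of $\gg X/(\log X)^C$ cubic fields $K$, with these completions and with $|\disc K|\leq X$, over which the average of $|\Sel_2(E/K)|/|\Sel_2(E/\Q)|$ is at most $3+o(1)$. In particular, $\rank E(K) \leq \rank E(\Q)+1$ for $\gg X/(\log X)^C$ such fields. \end{theorem}

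The number $3$ is the one suggested by the model of Poonen and Rains \cite{PR}.

The equality $E(K)=E(\Q)$ is the \emph{Diophantine stability} of Mazur and Rubin \cite{MRstab}, who studied it for cyclic extensions. Lemke Oliver and Thorne \cite{LOT} counted non-abelian fields in which the rank does grow. Upper bounds for the rank in non-Galois cubic fields and related extensions were obtained by Shnidman--Weiss \cite{SW} for curves with a $3$-isogeny, and by Kundu--Lei--Sprung \cite{KLS} and Pathak--Ray \cite{PathakRay} for certain curves of rank zero. The cubic fields in these last three works have a fixed quadratic resolvent, so they number at most $X^{1/2+o(1)}$.

One expects $E(K)=E(\Q)$ for a positive proportion of all cubic fields. We do not prove this; Remark \ref{rmk:log} explains what is missing. Nor do we treat curves with a rational point of order two.

\subsection{Other results} Theorem \ref{introThm1} has a consequence in degree four. Keliher \cite{Keliher} studied stability in quartic fields with a fixed cubic resolvent. Since we can move the resolvent, we again come within a power of $\log X$ of the number of all fields.

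\begin{theorem}\label{introThm3} Let $E$ be as above. There are $\gg_E X/(\log X)^C$ quartic fields $L$ with Galois group $S_4$ and $|\disc L| \leq X$ such that $\rank E(L) - \rank E(\Q) \leq \dim_{\F_2}\Sel_2(E/\Q)$. In particular, if $\Sel_2(E/\Q)=0$, then $E(L)$ is finite for all of them. \end{theorem}

The paper is laid out as follows. Section \ref{sec:statement} states the Selmer bound, and section \ref{sec:prelim} collects preliminaries. Section \ref{sec:LL} contains the lifting law and the resulting description of Selmer elements as orbits, first over fields and then integrally. Sections \ref{sec:lattice} and \ref{sec:short} contain the two estimates that are needed to count these orbits. The theorems are proved in section \ref{sec:proofs}.

\subsection{A note on the proofs} A lifting law, in the sense of \cite{Pollack}, lifts a generic element of one representation to the minimal orbit of a larger group. We use the term in the same spirit. Let $M$ be the cubic field generated by a point of order two on $E$, and $W$ the eight-dimensional symplectic space of cubes twisted by $M$. We lift a cubic polynomial $F$, with root field $K$, to the cone over the Lagrangian Grassmannian of $W$, which is a minimal orbit of $\Sp_8$. The stabilizer of the lift in $\Res_{M/\Q}\PGL_2$ is the kernel of the trace $\Res_{K/\Q}E[2] \rightarrow E[2]$. Selmer elements thus become Lagrangian sublattices of symplectic lattices. We must count these in a large family of lattices at once, and the difficulty is to control the lattices that have short vectors. A short vector is a twisted cube of small discriminant, and such cubes can be counted because $W$ is prehomogeneous.

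For $M=\Q^3$ the analogous problem is a second moment. Bhargava--Shankar--Swaminathan \cite{BSS} bounded the second moment of $|\Sel_2|$ over all elliptic curves, and this is the work closest to ours. They fix one element of a pair and count the other, which has no meaning when $M$ is a field. Our families, and the idea of fixing the leading coefficient of a cubic form and summing over a genus, come from Bhargava--Hanke--Shankar \cite{BHS}. Orbits on non-linear varieties are counted in \cite{ABS, SSS}. Combining a count over a compact set of lattices with a uniform integrability bound is the strategy of Eskin--Margulis--Mozes \cite{EMM}.

\subsection{Notation} Throughout, $E: y^2 = f_E(x)$ with $f_E$ a monic irreducible cubic, $M = \Q(\mu)$ with $f_E(\mu)=0$, and $\cO$ is the ring of integers of $M$. We write $S_0$ for the set consisting of $\infty$, $2$, $3$ and the primes of bad reduction, and $S$ for a finite set of places containing $S_0$. Thus $M$ is unramified outside $S$. The letter $a$ always denotes a large prime that is \emph{inert in $M$}; such primes have positive density. The letter $k$ denotes a field of characteristic $0$.

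For a semisimple $\Q$-group $G$ we put $[G]=G(\Q)\backslash G(\A)$, with Tamagawa measure. Implied constants may depend on $E$, on the local conditions and on the test functions in use, but never on $a$ or on the parameters $A$ and $Y$ below. The exponents $C, C_0, C_1,\ldots$ are absolute.

\section{Statement of the Selmer bound}\label{sec:statement} In this section we define the groups and the families that appear in Theorem \ref{introThm2}, and state the precise result.

\subsection{The new part of the Selmer group} Let $K$ be a cubic field. Restriction followed by corestriction is multiplication by $3$, so
\[ \Sel_2(E/K) = \Sel_2(E/\Q) \oplus \Sel(K), \]
where $\Sel(K)$ is the kernel of corestriction. Let $J$ be the kernel of the trace $\Res_{K/\Q}E[2] \rightarrow E[2]$, a direct summand of order $16$. Then $\Sel(K)$ is the subgroup of $H^1(\Q,J)$ cut out by the local conditions
\[ \cL_v = \ker\big( E(K\otimes \Q_v)/2 \rightarrow E(\Q_v)/2\big) \subseteq H^1(\Q_v,J). \]
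We use three standard properties of these. First,
\begin{equation}\label{eq:localsize} |\cL_v|/|J(\Q_v)| = |4|_v^{-1} \quad\text{for every place } v. \end{equation}
Second, if $p \notin S$, the classes in $\cL_p$ vanish over $\Q_p^{ur}$, because $E(K\otimes\Q_p^{ur})$ is $2$-divisible. Third, $\cL_a=0$ if $K \otimes \Q_a$ is not a field, because $E$ has no point of order two over an extension of $\Q_a$ of degree at most two.

\subsection{The families} Let $\cP$ be the variety of separable polynomials $F = z^3+F_1z+F_0$, with volume form $dF = dF_1\wedge dF_0$. For $F \in \cP(k)$ put $K_F = k[z]/(F)$, and for $t \in k^\times$ put $F^t = z^3+t^2F_1z+t^3F_0$. We identify $K_{F^t}$ with $K_F$.

Fix a closed disc $\Omega_\infty \subseteq \cP(\R)$ and, for each prime $p \in S$, a nonempty compact open set $\Omega_p \subseteq \cP(\Q_p)$ of integral polynomials. We assume that, for some $p \in S$, all elements of $\Omega_p$ are irreducible. For $p \notin S$, let $\Omega_p$ be the set of integral $F$ with $p^2 \nmid \disc F$. Its volume is $1+O(p^{-2})$.

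\begin{definition} Let $\cF(a,Y)$ be the set of $F \in \cP(\Q)$ such that
\begin{enumerate}
\item for some integer $b$ with $0<b<a$, the polynomial $aF(z+b/a) = az^3+3bz^2+cz+d$ has integer coefficients;
\item $F^{1/Y} \in \Omega_\infty$, and $F \in \Omega_p$ for all primes $p \in S$;
\item the discriminant $a^4\disc F$ of the polynomial in (1) is not divisible by the square of any prime outside $S$.
\end{enumerate}
Let $\cF_{A,Y}$ be the union of the $\cF(a,Y)$ over the primes $a \in [A,2A]$ that are inert in $M$. \end{definition}

Away from $S$, these are the $a$-monogenized cubic fields of \cite{BHS}. We will see that there are $\asymp A^4Y^5/\log A$ of them, with discriminants of size $A^4Y^6$. So we want $Y$ to be as small as possible.

\begin{theorem}\label{thm:main} There is an absolute constant $C_0$ such that, as $A \rightarrow \infty$ with $(\log A)^{C_0} \leq Y \leq A^{1/4}$,
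\[ \sum_{F \in \cF_{A,Y}} |\Sel(K_F)| \leq (3+o(1))\,|\cF_{A,Y}|. \]
\end{theorem}

\section{Preliminaries}\label{sec:prelim} In this section we recall the space of twisted cubes and its forms, and count the families just defined.

\subsection{Twisted cubes}\label{subsec:cubes} See \cite{GanSavin, Pollack} for details. Write $\tr$ and $N$ for the trace and norm of $M$, $z^\#$ for the quadratic map with $zz^\#=N(z)$, and $z \times z' = (z+z')^\#-z^\#-z'^\#$. We view an element $w=(w_0,w_1,w_2,w_3)$ of $W = \Q \oplus M \oplus M \oplus \Q$ as the polynomial function
\[ w(z) = w_0 + \tr(w_1z) + \tr(w_2z^\#) + w_3N(z) \]
on $M$. Over $\overline{\Q}$ we have $z=(z_1,z_2,z_3)$, and $W$ consists of the polynomials of degree at most one in each $z_i$. Let $W_{\leq j}$ be the subspace of total degree at most $j$, and put $W(\Z_p) = \Z_p \oplus \cO_p\oplus\cO_p\oplus\Z_p$. The symplectic and quartic forms on $W$ are
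\begin{align*}
\langle w,w'\rangle &= w_0w_3' - \tr(w_1w_2') + \tr(w_2w_1') - w_3w_0', \\
q(w) &= (w_0w_3-\tr(w_1w_2))^2 + 4w_0N(w_2)+4w_3N(w_1)-4\tr(w_1^\#w_2^\#).
\end{align*}
The group $\Res_{M/\Q}\GL_2$ acts on $W$ by making a fractional linear substitution in each $z_i$ and clearing denominators. An element $g$ multiplies the two forms by $N(\det g)$ and $N(\det g)^2$. Let $\widetilde{G} \subseteq \GSp(W)$ be the image, and put
\[ G = \widetilde{G}/\mathbf{G}_m = \Res_{M/\Q}\PGL_2, \qquad H = \Res_{M/\Q}\SL_2. \]
The affine substitutions form a Borel subgroup $B \subseteq G$, which preserves each $W_{\leq j}$.

The group $H$ acts absolutely irreducibly, and $q$ generates its invariants. For $\delta \neq 0$, the hypersurface $q=\delta$ is one geometric orbit. A point on it is uniquely the sum of two pure tensors, and these are conjugate over $\Q[x]/(x^2-\delta)$; this is the first lifting law of \cite{Pollack}. Geometrically, the stabilizer in $H$ is therefore the torus $\{t_1t_2t_3=1\}$. Its character group affords the Galois representation $\rho \otimes \chi_\delta$, where $\rho$ is the two-dimensional Artin representation of $M$ and $\chi_\delta$ is the character of $\Q(\sqrt{\delta})$.

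\subsection{The Lagrangian cone and its forms}\label{subsec:forms} Let $\cX \subseteq \wedge^4W$ be the variety of nonzero vectors $v_1\wedge v_2\wedge v_3\wedge v_4$ for which the $v_i$ span a Lagrangian subspace. It is smooth of dimension $11$. We let a similitude $g$ with multiplier $m$ act on $\cX$ by $m^{-2}\wedge^4g$. This defines an action of $\PGSp(W)$, and so of $G$. There is a nowhere vanishing $\PGSp(W)$-invariant volume form $\omega$ on $\cX$, which is homogeneous of degree $5$ under scaling. We also fix an invariant volume form $dg$ on $G$.

A class $\beta \in H^1(\Q,G)$ is a quaternion algebra over $M$, and the obstruction to lifting it to $\widetilde{G}$ is its corestriction to $\Q$. We call $\beta$ \emph{admissible} if its corestriction is trivial and it is split at all places not above $S$. There are finitely many such $\beta$, and each is represented by a cocycle in $\widetilde{G}\cap \Sp(W)$. Twisting by this cocycle gives groups $G_\beta$ and $H_\beta$, and a space $W_\beta$ with a symplectic and a quartic form. The twist $\cX_\beta$ is the Lagrangian cone of $W_\beta$. The forms $\omega$ and $dg$ descend, and the last paragraph of subsection \ref{subsec:cubes} remains true. For $p \notin S$ we fix a trivialization of the twist over $\Q_p$, integral for almost all $p$, and use it to identify $W_\beta(\Q_p)$ with $W(\Q_p)$.

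The volume of $[G_\beta]$ is $2$. An admissible $\beta$ ramifies at an even number of the real places of $M$, so it splits at one of them. In particular, $G_\beta(\R)$ contains nontrivial unipotent elements.

\subsection{The size of the families} Put $\varpi_n = \vol(\Omega_\infty)\prod_{p \leq n}\vol(\Omega_p)$ and $\varpi = \lim_n \varpi_n>0$.

\begin{lemma}\label{lem:family} Let $A\rightarrow \infty$ with $\log A\leq Y \leq A^{1/4}$. Then $|\cF_{A,Y}| \sim \varpi Y^5\sum_a a^3$, where $a$ runs over the inert primes in $[A,2A]$. For $F \in \cF_{A,Y}$, the algebra $K_F$ is a non-Galois cubic field with $|\disc K_F| \asymp A^4Y^6$, and each field arises from $O(1)$ polynomials $F$. \end{lemma}
\begin{proof} In terms of the integers $a,b,c,d$ we have
\[ F_1 = \frac{c}{a}-\frac{3b^2}{a^2}, \qquad F_0 = \frac{d}{a}-\frac{bc}{a^2}+\frac{2b^3}{a^3}. \]
Thus $F$ determines $a$, and determines $b$ through the residues of $a^2F_1$ and $a^3F_0$ modulo $a$.

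Let $R\subseteq K_F$ be the cubic ring of the binary form $(a,3b,c,d)$, and $\theta$ the root of $aF(z+b/a)$ in $K_F$. The discriminant of $R$ has size $A^4Y^6$, is squarefree outside $S$, and has bounded valuation at the primes of $S$. Hence $K_F$ is non-Galois and $R$ has bounded index in its maximal order. The element $a\theta$ is primitive in $R/\Z$ and generates a subring of index $a$. In the Euclidean plane $(K_F\otimes\R)/\R$ it has length $\asymp AY$, whereas $R/\Z$ has covolume $\asymp A^2Y^3$. So $R$ determines $a\theta$ up to sign and translation, and arises from at most two $F$. This proves the last sentence of the lemma.

Now impose condition (3) only at the primes $p \leq n$, where $n$ is fixed and exceeds the primes in $S$. Counting the pairs $(c,d)$ for each $b$ gives $(\varpi_n+o(1))a^3Y^5$ polynomials. Put $Z = Y(\log A)^2$. For $n<p\leq Z$, the ranges of $c$ and $d$ are longer than $p^2$, so these primes remove $O(a^3Y^5/n)$ polynomials. Finally, the number of cubic orders with discriminant at most $X$ in absolute value and divisible by $p^2$ is $O(X/p^2)$, uniformly in $p$ \cite{DH, BBP}. So the primes $p>Z$ remove $O(A^4Y^6/Z) = o(A^4Y^5/\log A)$ polynomials for all $a$ together. Letting $n \rightarrow \infty$ finishes the proof. \end{proof}

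\section{The lifting law}\label{sec:LL} In this section we lift cubic polynomials to $\cX$, and use the lift to turn Selmer elements into orbits. The lifting law is proved in subsection \ref{subsec:LL}. Rational orbits are treated in subsection \ref{subsec:field}, and integral orbits in subsection \ref{subsec:integral}.

\subsection{The lifting law}\label{subsec:LL} Let $F = z^3+F_2z^2+F_1z+F_0$ be separable over $k$. We regard $F$ as a binary quartic form with a root at $\infty$. Let $\PGL_2$ act on binary quartics by substitution, twisted by $\det^{-2}$. The stabilizer of $F$ is the Klein four-group $V_F$ whose nontrivial elements are
\[ \iota_\theta(z) = \theta + \frac{F'(\theta)}{z-\theta}, \qquad F(\theta)=0; \]
see \cite{BS}. It permutes the four roots simply transitively, and is isomorphic to the kernel of the norm $\Res_{K_F/k}\mu_2 \rightarrow \mu_2$. Define
\[ J_F = \{(\iota_1,\iota_2,\iota_3) \in V_F^3 : \iota_1\iota_2\iota_3=1\} \subseteq \Res_{M/\Q}V_F \subseteq G. \]
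Inside $\Res_{K_F\otimes M/k}\mu_2$, this is the group of $3\times 3$ arrays of signs with all row and column products equal to $1$. Reading the array the other way identifies $J_F$ with the module $J$ of section \ref{sec:statement}, for $K=K_F$.

Let $e_1 = \tr(z)$, $e_2=\tr(z^\#)$ and $e_3=N(z)$, and let $m_1,m_2$ be a $\Z$-basis of the elements of trace zero in $\cO$. Put
\[ u_2 = e_2+\tfrac{2}{3}F_2e_1+F_1, \qquad u_3 = e_3-\tfrac{1}{3}F_1e_1-2F_0, \]
and
\[ \kappa(F) = \tr(m_1z)\wedge \tr(m_2z)\wedge u_2\wedge u_3 \in \wedge^4W(k). \]
For $x = v_1\wedge v_2\wedge v_3\wedge v_4$, let $Q_1(x)(\zeta)$ be the determinant of the four polynomials $v_j(\zeta,z_2,z_3)$ in the basis $1,z_2,z_3,z_2z_3$. This is a binary quartic in $\zeta$ over $\overline{k}$. Define $Q_2(x)$ and $Q_3(x)$ in the same way. For $g=(g_1,g_2,g_3) \in G(\overline{k})$ we have $Q_i(gx) = g_iQ_i(x)$.

\begin{theorem}\label{thm:LL} The vector $\kappa(F)$ lies in $\cX(k)$, and has the following properties.
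\begin{enumerate}
\item $Q_i(\kappa(F)) = c_iF$, where the $c_i$ are nonzero and independent of $F$.
\item The stabilizer of $\kappa(F)$ in $G$ is $J_F$.
\item The substitution $z \mapsto z+s$, for $s \in k$, takes $\kappa(F)$ to $\kappa(F(z+s))$. If $F \in \cP(k)$, the substitution $z \mapsto z/t$ takes $\kappa(F)$ to $t^{-1}\kappa(F^t)$.
\end{enumerate}
\end{theorem}
\begin{proof} We work over $\overline{k}$. The subspace $I_F$ defined by $\kappa(F)$ is spanned by $u_2$, $u_3$ and the differences $z_i-z_j$. In coordinates, $u_2=(F_1,\frac23F_2,1,0)$ and $u_3=(-2F_0,-\frac13F_1,0,1)$. Hence $\langle u_2,u_3\rangle = F_1-F_1=0$, and both are orthogonal to $(0,m,0,0)$ when $\tr(m)=0$. So $I_F$ is Lagrangian.

Set $z_1=\zeta$. Modulo the span of $z_2-\zeta$ and $z_3-\zeta$,
\[ u_2 \equiv z_2z_3+2\zeta^2+2F_2\zeta+F_1, \qquad u_3 \equiv \zeta z_2z_3-F_1\zeta-2F_0. \]
Thus $\zeta u_2-u_3 \equiv 2F(\zeta)$. This gives (1) for $i=1$, and by symmetry for all $i$.

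For (2), consider the $J_F$-orbit of the line through $z_1-z_2$. The elements $(\iota,\iota,1)$ fix this line, and the elements $(\iota,1,\iota)$ represent their cosets. The element $(\iota_\theta,1,\iota_\theta)$ takes it to the line through
\begin{equation}\label{eq:utheta} \prod_{i}(z_i-\theta)-F'(\theta)(z_3-\theta) = u_3-\theta u_2-F'(\theta)(z_3-e_1/3), \end{equation}
the equality following from $F(\theta)=0$. The three vectors $(1,\theta,F'(\theta))$ are linearly independent, so the orbit spans $I_F$. Hence $J_F$ preserves the line through $\kappa(F)$. It fixes $Q_1(\kappa(F))$, and $Q_1$ is linear, so it fixes $\kappa(F)$. Conversely, by (1) the stabilizer lies in $V_F^3 = J_F \times (V_F,1,1)$. The element $(\iota_\theta,1,1)$ takes $z_1-z_2$ to a multiple of $(z_1-\theta)(z_2-\theta)-F'(\theta)$. This is not in $I_F$, since its quadratic part is not symmetric. This proves (2).

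The left side of (\ref{eq:utheta}) shows that $I_F$ is compatible with translation. Translation does not change leading terms, so the first half of (3) follows. Finally, $w(z)\mapsto t^3w(z/t)$ has multiplier $t^3$, and takes the four factors of $\kappa(F)$ to $t^2$, $t^2$, $t$ and $1$ times those of $\kappa(F^t)$. \end{proof}

\begin{corollary}\label{cor:jacobian} The map $\pi: G \times \cP \rightarrow \cX$, $(g,F) \mapsto g\kappa(F)$, is \'etale, and its fibers are the cosets of the groups $J_F$. There is $c \in \Q^\times$ with $\pi^*\omega = c\, dg\wedge dF$. \end{corollary}
\begin{proof} The two invariants of the quartic $F \in \cP$ are constant multiples of $F_1$ and $F_0$. So parts (1) and (2) of the theorem describe the fibers. The quotient of $G \times\cP$ by the finite \'etale group scheme $J_F$ therefore injects into $\cX$. Both are smooth of dimension $11$, so this injection is an open immersion, and $\pi$ is \'etale. The ratio $\pi^*\omega/(dg\wedge dF)$ is then a unit on $\cP$, and so is a constant times a power of $\disc F$. The forms $\omega$ and $dF$ both have degree $5$, so by (3) the power is zero. \end{proof}

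\subsection{Orbits over a field}\label{subsec:field} Write $\cX^\circ$ for the image of $\pi$. It maps to $\cP$, and the fiber over $F$ is $G/J_F$. Let $\beta(\xi) \in H^1(k,G)$ be the image of $\xi \in H^1(k,J_F)$. Given $\beta$, the $G_\beta(k)$-orbits on the $k$-points of $\cX_\beta^\circ$ over $F$ are in bijection with the classes $\xi$ for which $\beta(\xi)=\beta$. The stabilizers are $J_F(k)$, and the bijection commutes with extension of $k$; see \cite{BGW}. We call $\xi$ the \emph{class} of a point in the corresponding orbit.

\begin{lemma}\label{lem:cor} If $K=K_F$ is a cubic field and $\xi \in \Sel(K)$, then $\beta(\xi)$ has trivial corestriction. \end{lemma}
\begin{proof} Represent $\xi$ by an element of $(K\otimes M)^\times$ whose norms to $K$ and $M$ are squares, and let $\theta \in K$ be the root of $F$. By the classical formulas of $2$-descent, $\beta(\xi)$ is the class of the conic $\tr_{K\otimes M/M}(\xi t^2/F'(\theta))=0$. Equivalently, it is the Clifford invariant of the transfer to $M$ of the binary form $F'(\theta)^{-1}\langle 1,-\xi\rangle$. On forms of even dimension and trivial discriminant, the Clifford invariant turns Scharlau transfers into corestriction \cite{Arason}. So $\cor_{M/\Q}\beta(\xi)$ is the Clifford invariant of
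\[ \tr_{K\otimes M/\Q}\big( F'(\theta)^{-1}f_E'(\mu)^{-1}\langle 1,-\xi\rangle\big). \]
This expression is symmetric in $K$ and $M$. It is therefore also the corestriction from $K$ of the conic $\tr_{K\otimes M/K}(\xi t^2/f_E'(\mu))=0$. The $2$-covering of $E$ over $K$ given by $\xi$ maps to this conic. So the conic is everywhere locally soluble, and its class is trivial. \end{proof}

The next lemma restricts the position of the Lagrangians that we will count.

\begin{lemma}\label{lem:position} Suppose $x \in \cX^\circ(\Q)$ has nonzero class, and let $I \subseteq W$ be its Lagrangian. Then $I \cap W_{\leq 0}=0$ and $\dim (I \cap W_{\leq 1}) \leq 1$. \end{lemma}
\begin{proof} Otherwise $I \otimes\overline{\Q}$ contains a nonzero polynomial that does not involve $z_1$. Then $Q_1(x)$ has degree less than four, so $\infty$ is one of its roots. These roots form a $V_F$-torsor over $M$, whose class is the image of the class of $x$ in $H^1(M,V_F)$. This image is thus zero. But $J_F$ is a direct summand of $\Res_{M/\Q}V_F$, so $H^1(\Q,J_F)$ injects into $H^1(M,V_F)$. \end{proof}

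\subsection{Integral orbits}\label{subsec:integral} Let $\Lambda$ be a $\Z_p$-lattice that is self-dual for $m^{-1}\langle\,,\,\rangle$. We say that $x \in \cX(\Q_p)$ is \emph{primitive} for $\Lambda$ if it is a primitive vector of $m^{-2}\wedge^4\Lambda$. This depends only on the homothety class of $\Lambda$, and is compatible with the action of $\PGSp(W)$.

For $p \notin S\cup\{a\}$, put $\Lambda_p=W(\Z_p)$ and $\cK_p = \PGL_2(\cO_p)$. At $a$, put
\[ \Lambda_a = \Z_a\oplus\cO_a\oplus a\cO_a\oplus a\Z_a. \]
This lattice is self-dual for $a^{-1}\langle\,,\,\rangle$. It consists of the integral polynomials whose reduction has degree at most one. So its homothety class is fixed by the Iwahori subgroup $\cK_a \subseteq \PGL_2(\cO_a)$ of elements that reduce into $B$. The index of $\cK_a$ is $a^3+1$.

\begin{proposition}\label{prop:integral} Let $F \in \cF(a,Y)$ and $\xi \in \Sel(K_F)$. For every $p \notin S$, there is a point of $\cX^\circ(\Q_p)$ over $F$ that has class $\xi$ and is primitive for $\Lambda_p$. Consequently, $\beta(\xi)$ is admissible. \end{proposition}
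\begin{proof} First let $p \neq a$. The four factors of $\kappa(F)$ are part of a basis of $\Lambda_p$, so $\kappa(F)$ is primitive. The class $\xi$ is given by a cocycle of $\mathrm{Gal}(\Q_p^{ur}/\Q_p)$ with values in $J_F(\Q_p^{ur})$. Since $p^2\nmid \disc F$, any root $\theta \in \Q_p^{ur}$ of $F$ is simple modulo $p$. Then $\iota_\theta$ is given by an integral matrix with unit determinant $-F'(\theta)$. Hence the cocycle takes values in $G(\Z_p^{ur})$. By Lang's theorem it is $\sigma \mapsto g^{-1}\sigma(g)$ for some $g \in G(\Z_p^{ur})$, and $g\kappa(F)$ is the required point.

Now let $p=a$. Since $a \nmid 3b$, the polynomial $az^3+3bz^2+cz+d$ has a root in $\Q_a$. So $\cL_a=0$, and $\xi$ is trivial at $a$. By Theorem \ref{thm:LL}(3), it suffices to see that $\kappa(F(z+b/a))$ is primitive. For this polynomial,
\[ au_2 = (c,2b,a,0), \qquad au_3=(-2d,-c/3,0,a). \]
These two vectors and the $\tr(m_iz)$ are part of a basis of $\Lambda_a$, and their wedge product is $a^2\kappa(F(z+b/a))$, as required.

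In particular $\beta(\xi)$ is split outside $S$, so it is admissible by Lemma \ref{lem:cor}. \end{proof}

\section{Lagrangians in a symplectic lattice}\label{sec:lattice} In this section we count Lagrangians in a single lattice. We need an asymptotic formula for lattices in a compact set, and an upper bound for all lattices.

\subsection{The asymptotic count} Fix an admissible $\beta$. For almost all $p$, the primitive points of $\cX(\Q_p)$ have volume
\begin{equation}\label{eq:primvol} p^{-11}(p-1)(p+1)(p^2+1)(p^3+1)(p^4+1) = 1+O(p^{-2}). \end{equation}
So $\omega$ defines a measure on $\cX_\beta(\A)$, the restricted product with respect to the primitive points. For a function $\Phi$ on this space, put $\Phi^Y(x) = \Phi(x_\infty/Y,x_f)$. We use the following known result.

\begin{theorem}\label{thm:FMT} If $\Phi$ is continuous with compact support, then $Y^{-5}\sum_{x \in \cX_\beta(\Q)}\Phi^Y(g^{-1}x) \rightarrow \int\Phi\,|\omega|$ as $Y \rightarrow\infty$, uniformly for $g$ in a compact subset of $\PGSp(W_\beta)(\A)$. \end{theorem}

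This is the count of rational points on a flag variety \cite{FMT}, in the form given by the equidistribution of expanding horospheres on congruence quotients of $\Sp_8(\R)$ \cite{MSG}. No constant appears because $\Sp_8$ and the stabilizer $\SL_4\ltimes \mathrm{Sym}^2$ of a point have Tamagawa number one. The uniformity is automatic, since the translates of $\Phi$ by a compact set are equicontinuous and have a common compact support.

\subsection{A uniform upper bound} By a \emph{symplectic lattice} we mean a lattice $L$ of rank $2n$, with a unimodular alternating form and a Euclidean norm, such that $L\otimes\R$ has an orthonormal symplectic basis. Its covolume is one. If $I_0\subseteq L$ is primitive and isotropic, then $I_0^\perp/I_0$ is again a symplectic lattice.

Let $e$ be a shortest nonzero vector of $L$, of length $\nu=\nu(L) \ll 1$, and put $\nu'=\nu(e^\perp/e)$. Then $\nu' \gg \nu$, and a sublattice of $L$ of rank $j$ has covolume $\gg \nu^j$. Let $\cN_n(Y)$ be the number of primitive Lagrangian sublattices of $L$ of covolume at most $Y$, and $\cN_n^*(Y)$ the number of those that do not contain $e$.

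\begin{proposition}\label{prop:upper} Let $n=4$ and $Y\geq 1$, and put $\lambda=\log(2+Y/\nu)$. Then
\[ \cN_4(Y) \ll Y^5+\lambda^2\big(Y^4\nu^{-4}+Y^3\nu^{-8}\big), \qquad \cN_4^*(Y) \ll Y^5+\lambda^2\,Y^4\nu^{-2}\nu'^{-6}. \]
\end{proposition}
\begin{proof} We go up in rank, allowing any $Y>0$ for $n<4$. For $n=1$ we have $\cN_1(Y) \ll 1+Y^2$, and at most one Lagrangian has covolume less than one.

Let $n \geq 2$. The Lagrangians containing $e$ correspond to the Lagrangians of $e^\perp/e$ of covolume at most $Y/\nu$. Suppose instead that $e \notin I$. Put $I_0=I\cap e^\perp$, and let $I'$ be the saturation of $I_0+\Z e$. Then $I'/e$ is a Lagrangian of $e^\perp/e$, say of covolume $h$. Moreover $I_0$ is the kernel of a primitive linear form $\phi$ on $I'$ with $\phi(e)\neq 0$. Thus $|\phi| \geq 1/\nu$, and $I_0$ has covolume $\nu h|\phi|$.

In the plane $I_0^\perp/I_0$, the generator of $I'/I_0$ has length $1/|\phi|$. The generator of $I/I_0$ is independent of it, so has length at least $|\phi|$. Its length is also at most $Y/(\nu h|\phi|)$. Hence
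\[ \nu^{-1} \leq |\phi| \leq (Y/\nu h)^{1/2}, \]
which forces $h \leq Y\nu$. Given $I'$ and $\phi$, there are $\ll (Y/\nu h|\phi|)^2$ choices of $I$. The dual of $I'$ has covolume $1/\nu h$ and all successive minima $\ll 1/\nu$. So for $T \geq 1/\nu$ it has $\ll T^n\nu h$ vectors of length at most $T$. Summing over dyadic ranges of $|\phi|$ gives
\[ \cN_2^*(Y) \ll \frac{Y^2}{\nu}\sum_{h \leq Y\nu}\frac{\log(2Y\nu/h)}{h}, \qquad \cN_n^*(Y) \ll \frac{Y^{1+n/2}}{\nu^{n/2}}\sum_{h\leq Y\nu}h^{-n/2}\quad (n \geq 3). \]
The sums are over the Lagrangians of $e^\perp/e$, whose covolumes satisfy $h \gg \nu'^{\,n-1}$. We estimate them dyadically.

For $n=2$, a term with $h<1$ contributes $\ll \lambda Y^2\nu^{-2}$, and the others contribute $\ll Y^3$. Adding the Lagrangians that contain $e$, we get
\[ \cN_2(Y) \ll 1+\lambda Y^2\nu^{-2}+Y^3. \]
For $n=3$, this yields $\cN_3^*(Y) \ll Y^{5/2}\nu^{-9/2}+\lambda Y^3\nu^{-3}+Y^4$, while the Lagrangians containing $e$ number $\ll 1+\lambda Y^2\nu^{-4}+Y^3\nu^{-3}$. There are no Lagrangians at all unless $Y \gg \nu^3$. Therefore
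\begin{equation}\label{eq:N3} \cN_3(Y) \ll Y^4+\lambda\big(Y^3\nu^{-3}+Y^2\nu^{-6}\big). \end{equation}
For $n=4$ we apply (\ref{eq:N3}) to $e^\perp/e$, whose minimum is $\nu'$. This gives
\[ \cN_4^*(Y) \ll Y^5+\lambda Y^4\nu^{-1}\nu'^{-3}+\lambda^2Y^3\nu^{-2}\nu'^{-6}, \]
and bounds the number of Lagrangians containing $e$ by $O(Y^4\nu^{-4}+\lambda Y^3\nu^{-6}+\lambda Y^2\nu^{-8})$. Both estimates follow. \end{proof}

\section{Short cubes}\label{sec:short} In this section we attach a symplectic lattice to each point of $[G_\beta]$, and show that the error terms of Proposition \ref{prop:upper} are small on average. We fix an admissible $\beta$ and drop it from the notation.

\subsection{The lattices $L_g$} For the primes $p \in S$, choose self-dual lattices $\Lambda_p \subseteq W(\Q_p)$, and put $\Lambda=\prod_p\Lambda_p$. Fix a norm $|\cdot|$ on $W(\R)$ that has an orthonormal symplectic basis. Given $g \in G(\A)$, lift it to $\tilde{g} \in \widetilde{G}(\A)$ and put
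\[ L_g = W(\Q)\cap \tilde{g}_f\Lambda. \]
A rational multiple of $\langle\,,\,\rangle$ and a multiple $\|v\|$ of $|\tilde{g}_\infty^{-1}v|$ make $L_g$ a symplectic lattice. We write $\nu(g)$ and $\nu'(g)$ for its minima; they are functions on $[G]$. The $x \in \cX(\Q)$ with $g_p^{-1}x$ primitive for all $\Lambda_p$ correspond, up to sign, to the primitive Lagrangian sublattices of $L_g$. The covolume of the sublattice is $|g_\infty^{-1}x|$.

\begin{lemma}\label{lem:tight} For every $\epsilon>0$ there is $r>0$, independent of $a$, such that the set of $g \in [G]$ with $\nu(g)<r$ has measure at most $2\epsilon$. \end{lemma}
\begin{proof} Dani's non-divergence theorem \cite{Dani} gives an $r$ with the following property. If $L \subseteq \R^8$ has covolume one, and $u_t$ is a unipotent one-parameter group that preserves no proper nonzero $L$-rational subspace, then the set of $t>0$ with $\nu(u_tL)<r$ has upper density at most $\epsilon$.

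Take a nontrivial $u_t$ in $H(\R)$. A proper nonzero rational subspace of $W$ cannot be preserved by all conjugates of $u_t$. Indeed, it would then be preserved by a geometric simple factor of $H$, and so, being rational, by all three. There are countably many rational subspaces, so Dani's theorem applies to $\tilde{g}_\infty^{-1}L_g$ for almost all $g$. Since the measure on $[G]$ is invariant under $u_t$, the lemma follows by Fatou's lemma. \end{proof}

\subsection{Nondegenerate cubes} Lemma \ref{lem:tight} gives too slow a rate to integrate $\nu^{-8}$. The next proposition supplies the exponent that we need.

\begin{proposition}\label{prop:cubes} The set of $g \in [G]$ for which $L_g$ contains a vector $v$ with $q(v)\neq 0$ and $\|v\|\leq r$ has measure $\ll r^8(\log a)^{C_1}$. It is empty unless $r \gg a^{-1/4}$. \end{proposition}
\begin{proof} We may assume $r$ is less than a small constant. We first pass from $G$ to $H$. The quotient of $G(\A)$ by $G(\Q)$ and the image of $H(\A)$ is a compact abelian group. The stabilizer of the homothety class of $\Lambda$ maps onto an open subgroup of it, which contains an open subgroup independent of $a$, since $\det$ takes all unit values on $\cK_a$. So it suffices to consider the lattices $L_{hg_0}$, for $h \in [H]$ and $g_0$ in a fixed finite set. Thus we must bound
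\begin{equation}\label{eq:siegel} \int_{[H]}\sum_{v \in W(\Q),\ q(v)\neq 0}\phi(h^{-1}v)\,dh, \end{equation}
where $\phi=\prod\phi_v$ is a product of characteristic functions. At $\infty$ we take a ball of radius $R \asymp a^{1/2}r$, and at $a$ we take $\Lambda_a$. At the primes of a fixed finite set $S_1\supseteq S$ we take fixed lattices, and elsewhere we take $W(\Z_p)$.

For $w=(w_0,w_1,aw_2,aw_3) \in \Lambda_a$ we have
\begin{equation}\label{eq:qmoda} q(w) \equiv 4aw_3N(w_1) \pmod{a^2}. \end{equation}
So the values of $q$ that occur in (\ref{eq:siegel}) are $\delta=aD/N_0$, where $N_0$ is a fixed integer supported on $S_1$, and $D$ is an integer with $0<|D| \ll ar^4$. This proves the second assertion. It also shows that $|D|<a$.

Fix $\delta$, and let $T$ be the stabilizer of a rational point with $q=\delta$. As $M$ is a field, $\rho\otimes\chi_\delta$ has no invariants, and $T$ is anisotropic. The number of rational orbits in one $H(\A)$-orbit is at most the order of the Tate--Shafarevich group of $T$. By Ono's formula \cite{Ono}, the product of this order and the Tamagawa number of $T$ is $|H^1(\Q,X^*(T))|$, which is bounded. Unfolding, the terms of (\ref{eq:siegel}) with $q(v)=\delta$ contribute
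\begin{equation}\label{eq:unfold} \ll L(1,\rho\otimes\chi_\delta)\,\sigma_\infty(\delta)\prod_p \frac{\sigma_p(\delta)}{L_p(1,\rho\otimes\chi_\delta)}, \end{equation}
where $\sigma_v(\delta)$ is the integral of $\phi_v$ over $\{q=\delta\}$ against $|dw/dq|_v$. We bound the factors in turn.

The $L$-function is the Hecke $L$-function of a nontrivial character of a quadratic field, or a product of two nontrivial Dirichlet $L$-functions. Its conductor is $O(a^4)$, so its value at $1$ is $O((\log a)^2)$. Also $L_p(1,\rho\otimes\chi_\delta)^{-1}\leq 9/4$ for all $p$.

If $p \notin S_1$ and $p \nmid aD$, then $\sigma_p(\delta)=p^{-7}|H(\F_p)|/|T(\F_p)|$, so the factor at $p$ is at most $1$. The lattice $\Lambda_a$ has volume $a^{-4}$, and $a \nmid D$, so (\ref{eq:qmoda}) and Hensel's lemma give $\sigma_a(\delta) \leq a^{-3}$. At $\infty$, the dilates of our piece of $\{q=\delta\}$ by $t \in [1,2]$ lie in the ball of radius $2R$. Hence $\sigma_\infty(\delta) \ll R^8/|\delta| \ll a^3r^8/|D|$.

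For the remaining primes, let $s_p(j)$ be the supremum of $\sigma_p(\delta')$ over the $\delta'$ with $v_p(N_0\delta')=j$. The function $\sigma_p$ is the density of the pushforward of $\phi_p\,dw$ under $q$. It is invariant under $(\Z_p^\times)^4$, which has index at most $8$ in $\Z_p^\times$. So $\sum_{j \geq 0}s_p(j)p^{-j}$ is finite for $p \in S_1$. For $p \notin S_1\cup\{a\}$ we get in the same way
\[ \sum_{j\geq 1}s_p(j)p^{-j} \leq 16\vol\{w \in W(\Z_p): p \mid q(w)\} \leq 64/p. \]
Summing (\ref{eq:unfold}) over $D$, we find that (\ref{eq:siegel}) is
\[ \ll r^8(\log a)^2\sum_{0<D<a}\frac{1}{D}\prod_{p \in S_1 \text{ or } p \mid D}\frac{9}{4}s_p(v_p(D)) \ll r^8(\log a)^2\prod_{p<a}\Big(1+\frac{144}{p}\Big). \]
This is the stated bound. \end{proof}

\subsection{Degenerate cubes} Vectors with $q(v)=0$ can be much shorter, and occur more often. For these we use Lemma \ref{lem:position}. Let $\cN(g,Y)$ be the number of primitive Lagrangian sublattices of $L_g$, of covolume at most $Y$, that come from points of $\cX^\circ(\Q)$ with nonzero class.

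\begin{proposition}\label{prop:UI} Let $1 \leq Y \ll a^{1/4}$. There is a function $\mathcal{E}\geq 0$ on $[G]$ with
\[ \cN(g,Y) \ll Y^5+\mathcal{E}(g), \qquad \int_{[G]}\mathcal{E}(g)\,dg \ll Y^4(\log a)^{C_2}. \]
\end{proposition}
\begin{proof} We need only consider those $g$ with $\cN(g,Y)>0$. For these, we take $\mathcal{E}$ to be one of the two error terms in Proposition \ref{prop:upper}. In every case we will have $\nu(g) \gg a^{-1}$, so that $\lambda \ll \log a$. Let $e$ be a shortest vector of $L_g$. Where $q(e) \neq 0$ we use the first error term. Proposition \ref{prop:cubes}, summed over the dyadic ranges of $\nu$, gives the desired bound.

Suppose that $q(e)=0$. Then $e$ is unstable for $H$, so by \cite{Kempf} it is contracted to $0$ by a cocharacter of $H$ defined over $\Q$. Hence $\beta$ is trivial, and a $G(\Q)$-translate of $e$ lies in $W_{\leq 1}$. It therefore suffices to integrate over the $g \in B(\Q)\backslash G(\A)$ for which $L_g$ has a shortest vector $e \in W_{\leq 1}$.

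We use the Iwasawa decomposition. The unipotent coordinate is a translation $z \mapsto z+s$, with $s \in M\backslash \A_M$. A torus element $z \mapsto tz$ acts on the four graded pieces of $W$ by $1$, $t$, $t^\#$ and $N(t)$. The idele classes of norm one form a compact group. So the $j$th graded piece of $L_g$, with the quotient norm, is $\ell_j$ times a lattice from a fixed compact family, for numbers $\ell_j$ with $\ell_0\ell_3=\ell_1\ell_2=1$. Without level at $a$, we would have $\ell_j=y^{2j-3}$, where $y$ is a power of $|t|$ and the measure is $y^{-6}d^\times y$.

At $a$ there are two double cosets. On a proportion $1/(a^3+1)$ of $\PGL_2(\cO_a)$, the graded pieces are those of $\Lambda_a$. This multiplies $\ell_0$ and $\ell_1$ by $a^{-1/2}$. On the rest, they are those of $a\Z_a\oplus a\cO_a\oplus\cO_a\oplus\Z_a$, which multiplies $\ell_0$ and $\ell_1$ by $a^{1/2}$. Thus we have two cusps:
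\begin{center}
\begin{tabular}{lll}
(I) & $\ell_0=a\ell_1^3$, & with measure $\ll \ell_1^6\,d^\times\ell_1$; \\
(II) & $\ell_0=a^{-1}\ell_1^3$, & with measure $\ll a^{-3}\ell_1^6\,d^\times\ell_1$.
\end{tabular}
\end{center}
Let $I$ be a Lagrangian counted by $\cN(g,Y)$. By Lemma \ref{lem:position}, $I$ does not contain $W_{\leq 0}$, so it is not contained in $W_{\leq 0}^\perp = W_{\leq 2}$. By the same lemma, the ranks of its graded pieces are $(0,0,3,1)$ or $(0,1,2,1)$. Its covolume is then $\gg \ell_2^3\ell_3$ or $\gg \ell_1\ell_2^2\ell_3$. Hence
\begin{equation}\label{eq:cutoff} \ell_0\ell_1\max(1,\ell_1^2) \gg Y^{-1}. \end{equation}

\emph{Suppose $e$ has degree one.} Then $\ell_1 \ll \nu \ll 1$. So (\ref{eq:cutoff}) rules out cusp (II), and in cusp (I) it gives $\ell_1 \gg (aY)^{-1/4}$. Consider the vectors of degree one in $L_g$ with length at most $r$. There are $\ll (r/\ell_1)^3$ choices of the leading term $w_1 \neq 0$. Translation by $s$ adds $\tr(w_1s)$ to the constant term, which is therefore uniformly distributed modulo $\ell_0$. So the average over $s$ of the number of such vectors is $\ll (r/\ell_1)^3(r/\ell_0) = r^4a^{-1}\ell_1^{-6}$. The part of this region with $\nu \leq r$ thus has measure $\ll r^4a^{-1}\log a$. We use the first error term, and sum over dyadic $r \gg (aY)^{-1/4}$. The result is
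\[ \ll (\log a)^3\sum_r \frac{r^4}{a}\big(Y^4r^{-4}+Y^3r^{-8}\big) \ll Y^4(\log a)^3. \]

\emph{Suppose $e$ has degree zero.} Then $\nu \asymp \ell_0 \ll 1$. In cusp (I) this gives $\ell_1 \ll a^{-1/3}$, contrary to (\ref{eq:cutoff}). So we are in cusp (II), where (\ref{eq:cutoff}) gives $(a/Y)^{1/6} \ll \ell_1 \ll a^{1/3}$. In particular $\ell_1$ is large. The lattice $e^\perp/e$ has graded pieces in degrees one and two, and its shortest vector, of length $\nu' \ll 1$, must have leading term $w_2 \neq 0$. There are $\ll (r/\ell_2)^3$ nonzero $w_2$ of length at most $r$. Translation by $s$ adds $w_2\times s$ to the term of degree one. This linear map of $s$ has determinant $2N(w_2) \neq 0$, so that term is uniformly distributed. Hence the proportion of $s$ with $\nu' \leq r$ is $\ll (r/\ell_2)^3(r/\ell_1)^3=r^6$. Since $\nu' \gg \nu$, the average of $\nu'^{-6}$ over $s$ is $O(\log a)$.

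By Lemma \ref{lem:position}, none of the Lagrangians that we count contains $e$, so we may use the second error term. Its integral is
\[ \ll Y^4(\log a)^3\int \ell_0^{-2}a^{-3}\ell_1^6\,d^\times\ell_1 \ll Y^4a^{-1}(\log a)^4. \]
This finishes the proof. \end{proof}

\begin{remark}\label{rmk:log} The exponent $8$ in Proposition \ref{prop:cubes} exactly balances the exponent $-8$ in Proposition \ref{prop:upper}. So even if the logarithms in Proposition \ref{prop:cubes} were removed, each dyadic range of $\nu$ could contribute equally to our bound. A positive proportion of cubic fields corresponds to bounded $Y$ and composite $a$. To reach it, one would need a further saving for the lattices that contain a whole Lagrangian of short vectors. \end{remark}

\section{The Selmer bound and its consequences}\label{sec:proofs} In this section we prove Theorem \ref{thm:main}, with $C_0=C_2+1$, and deduce the theorems of the introduction.

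\subsection{The average count} Fix an admissible $\beta$ and a finite set of places $S' \supseteq S$. For $v \in S'$, let $\Phi_v \geq 0$ be a continuous function of compact support on $\cX_\beta(\Q_v)$. For $p \notin S'$, let $\Phi_p$ be the characteristic function of the points that are primitive for $\Lambda_p$. Put $\Phi=\prod_v\Phi_v$ and
\[ \Theta(g) = \sum_x \Phi^Y(g^{-1}x), \]
where the sum is over the $x \in \cX_\beta^\circ(\Q)$ with nonzero class. The lattice $\Lambda_a$ is the image of $W(\Z_a)$ under a similitude $\eta_a$. So $\Phi$ is the translate by $\eta_a$ of a function that does not depend on $a$, and $\int\Phi\,|\omega|$ does not depend on $a$.

\begin{proposition}\label{prop:count} As $A \rightarrow\infty$, with $a \in [A,2A]$ and $(\log A)^{C_0}\leq Y\leq A^{1/4}$,
\[ \int_{[G_\beta]}\Theta(g)\,dg \leq \Big(2\int\Phi\,|\omega|+o(1)\Big)Y^5. \]
\end{proposition}
\begin{proof} Given $\epsilon$, choose $r$ as in Lemma \ref{lem:tight}. If $\nu(g) \geq r$, then by Mahler's criterion $g\eta_a$ lies in a fixed compact subset of $[\PGSp(W_\beta)]$. By Theorem \ref{thm:FMT}, these $g$ contribute at most $(2\int\Phi\,|\omega|+o(1))Y^5$.

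For any $g$, a point $x$ that contributes to $\Theta(g)$ spans a Lagrangian of $L_g$ of covolume $O(Y)$, and each Lagrangian accounts for boundedly many $x$. So $\Theta(g) \ll \cN(g,O(Y))$. By Proposition \ref{prop:UI}, the $g$ with $\nu(g)<r$ contribute $O(\epsilon Y^5+Y^4(\log a)^{C_2})$. The second term is $o(Y^5)$, and $\epsilon$ was arbitrary. \end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}] Let $S'$ consist of $\infty$ and the primes up to $n$. We take $n$ so large that $S' \supseteq S$, and that $\omega$, $dg$ and the constant $c$ of Corollary \ref{cor:jacobian} have good reduction outside $S'$.

Fix an admissible $\beta$ and $v \in S'$. Over a small open set $U \subseteq \cP(\Q_v)$, the algebras $K_F$ are identified with one another, and so are the groups $\cL_v$. The points of $\cX_\beta^\circ(\Q_v)$ over $U$ with a given class form a copy of $U \times G_\beta(\Q_v)/J_F(\Q_v)$. Using a partition of unity, we can thus choose $\Phi_v \geq 0$, bounded and compactly supported in $\cX_\beta^\circ(\Q_v)$, such that
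\[ \int_{G_\beta(\Q_v)}\Phi_v(g^{-1}x)\,dg = \begin{cases} 1 & \text{if $x$ lies over $\Omega_v$ and its class is in $\cL_v$,} \\ 0 & \text{otherwise.}\end{cases} \]
By Corollary \ref{cor:jacobian},
\begin{equation}\label{eq:localmass} \int\Phi_v\,|\omega|_v = |c|_v\int_{\Omega_v}\frac{|\{\xi \in \cL_v:\beta(\xi)=\beta_v\}|}{|J_F(\Q_v)|}\,|dF|_v. \end{equation}
We can take $\Phi_v$ locally constant for finite $v$. The function $\Phi_\infty$ can be taken continuous away from the points over the boundary of $\Omega_\infty$. It then has continuous majorants with nearly the same integral, so Proposition \ref{prop:count} applies to it.

Let $F \in \cF(a,Y)$, and let $\xi \in \Sel(K_F)$ be nonzero with $\beta(\xi)=\beta$. Let $x \in \cX_\beta^\circ(\Q)$ represent the corresponding orbit. Its stabilizer $J_F(\Q)\subseteq E(K_F)[2]$ is trivial, as $K_F \not\simeq M$. So this orbit contributes $\int_{G_\beta(\A)}\Phi^Y(g^{-1}x)\,dg$ to the integral of $\Theta$. The local factor at $v \in S'$ is $1$; at $\infty$ this uses Theorem \ref{thm:LL}(3). By Proposition \ref{prop:integral}, the factor at $p \notin S'$ is at least $\vol(\cK_p)$. Hence the contribution is at least
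\[ \prod_{p \notin S'}\vol(\cK_p) = \frac{1+O(1/n)}{a^3+1}. \]
Distinct pairs $(F,\xi)$ give distinct orbits, and $\beta(\xi)$ is always admissible.

Now sum over $\beta$. An admissible $\beta$ is determined by its localizations at $S$. So by (\ref{eq:localmass}), (\ref{eq:localsize}), (\ref{eq:primvol}) and the product formula,
\[ \sum_\beta\int\Phi\,|\omega| \leq (1+O(1/n))\prod_{v \in S'}|c/4|_v\vol(\Omega_v) = (1+O(1/n))\varpi_n. \]
Proposition \ref{prop:count} now gives
\[ \sum_{F \in \cF(a,Y)}\big(|\Sel(K_F)|-1\big) \leq \big(2+O(1/n)+o(1)\big)\varpi_n\,a^3Y^5, \]
uniformly for $a \in [A,2A]$. We sum over $a$, compare with Lemma \ref{lem:family}, and let $n \rightarrow \infty$ after $A$. \end{proof}

\subsection{Cubic fields} Take $Y=(\log A)^{C_0}$, and choose $A$ so that $A^4Y^6$ is a small constant times $X$. By Lemma \ref{lem:family}, any positive proportion of $\cF_{A,Y}$ gives $\gg X/(\log X)^{C}$ distinct fields with $|\disc K| \leq X$, where $C=C_0+1$. By Theorem \ref{thm:main}, the proportion of $F \in \cF_{A,Y}$ with $|\Sel(K_F)| \geq 4$ is at most $2/3+o(1)$.

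\begin{proof}[Proof of Theorem \ref{introThm2}] Let $S$ contain $S_0$, the given places, and one more prime. Take each $\Omega_v$ to be a small neighborhood of a polynomial that defines the prescribed algebra, if there is one, and take it to consist of irreducible polynomials at the extra prime. Since $\rank E(K)-\rank E(\Q) \leq \dim\Sel(K)$, the theorem follows from the preceding paragraph. \end{proof}

\begin{proof}[Proof of Theorem \ref{introThm1}] Prescribe that every place of $S_0$ splits completely in $K$. Then $K$ is totally real. Local root numbers are $1$ at finite places of good reduction, so the root numbers satisfy $w(E/K)=w(E/\Q)^3=w(E/\Q)$. For an elliptic curve over a totally real field, the root number is $-1$ to the power of the corank of the $2^\infty$-Selmer group. This is \cite[Theorem 1.5]{GM}, which completes work of Monsky, Dokchitser--Dokchitser and Nekov\'a\v{r}. Since $E(K)[2]=0$, the Cassels--Tate pairing shows that the corank has the same parity as $\dim\Sel_2$, over $K$ and over $\Q$. So $\dim\Sel(K)$ is even. Hence $\Sel(K_F)=0$ for a proportion at least $1/3-o(1)$ of the family.

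Suppose $\Sel(K)=0$. Then the kernel of the trace $E(K)\rightarrow E(\Q)$ is finite. So if $P \in E(K)$, then $3P-\tr P$ is torsion. There are only finitely many torsion points of degree three, so $3P \in E(\Q)$ unless $K$ is one of finitely many fields. The points $P$ with $3P \in E(\Q)$ generate a single number field, which again excludes only finitely many $K$. For all other $K$, we get $E(K)=E(\Q)$. \end{proof}

\subsection{Quartic fields} The deduction of Theorem \ref{introThm3} compares the Selmer groups of quadratic twists, following Mazur--Rubin \cite{MRtwists} and Keliher \cite{Keliher}.

\begin{proof}[Proof of Theorem \ref{introThm3}] Fix a set $\Sigma$ of $|S_0|+1$ primes outside $S_0$ that are inert in $M$. In the previous proof, require also that the primes of $\Sigma$ split completely. We obtain $\gg X/(\log X)^C$ fields $K=K_F$ with $\Sel(K)=0$.

Consider the classes in $H^1(\Q,V_F)$ that are trivial at $S_0$ and unramified outside $\Sigma$. By the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW}, there are at least $4^{|\Sigma|-|S_0|}=4$ of them. A nonzero one is given by an element $\gamma \in K^\times$ of square norm, and defines an $S_4$-quartic field $L$ with cubic resolvent $K$. The three-dimensional Artin representation of $L$ is induced from the character of $K(\sqrt{\gamma})/K$. Hence $|\disc L| \ll |\disc K|$, and
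\[ \rank E(L)-\rank E(\Q) = \rank E^\gamma(K), \]
where $E^\gamma$ is the quadratic twist.

The $2$-Selmer groups of $E$ and $E^\gamma$ over $K$ have the same local conditions. Above $S_0$, this is because $\gamma$ is a local square. Above $\Sigma$, it is because the local $H^1$ of $E[2]$ vanishes. Elsewhere, both conditions consist of the unramified classes. So $\Sel_2(E^\gamma/K)=\Sel_2(E/K)=\Sel_2(E/\Q)$, and the theorem follows. \end{proof}

\end{document}
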